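\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\turn}{\operatorname{turn}}

\title[Twist intervals and rigidity of Reeb flows]{Twist intervals and the rigidity of Reeb flows with two periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the boundary of a smooth star-shaped domain in $\R^4$ carries finitely many closed characteristics, then its interior is symplectomorphic to an open irrational ellipsoid. No arithmetic condition is imposed. More generally, every contact form on a closed connected three-manifold with exactly two simple periodic orbits is at contact Banach--Mazur distance zero from a quotient of an ellipsoid. The proof uses a twist interval, associated with a binding orbit, that records all invariant measures. We show that the size of this interval bounds the distance to an ellipsoid, and that the interval is a point for flows with two periodic orbits. The same method shows that every smooth pseudo-rotation of the two-sphere is a limit, in Hofer's metric, of conjugates of a rigid rotation.
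\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The simplest Hamiltonian system with two degrees of freedom is a pair of uncoupled harmonic oscillators. Its sublevel sets are the ellipsoids
$$
E(a,b):=\left\{(z_1,z_2)\in\C^2:\ \frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}\leq 1\right\},\qquad a,b>0.
$$
Write $z_1=|z_1|e^{2\pi i\varphi}$, $z_2=|z_2|e^{2\pi i\theta}$ and $y=\pi|z_2|^2/b$. The standard Liouville form restricts to a contact form on $\partial E(a,b)$. This form and its Reeb vector field are
\begin{equation}\label{eq:model}
\lambda_{a,b}=a(1-y)\,d\varphi+by\,d\theta,\qquad R_{a,b}=\frac1a\,\partial_\varphi+\frac1b\,\partial_\theta .
\end{equation}
If $a/b$ is irrational, there are exactly two simple periodic orbits, with periods $a$ and $b$.

A \emph{star-shaped domain} is a compact domain $X\subset\R^4$ whose boundary is smooth and transverse to the radial vector field. Its closed characteristics are the simple periodic Reeb orbits of $\partial X$. Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu used Embedded Contact Homology (ECH) to show that, when there are finitely many of them, their numerical data are those of an ellipsoid. See \cite{Hut26} for a survey. We write $\vartheta(\gamma)$ for the rotation number of a periodic orbit $\gamma\subset S^3$ in the Seifert framing.

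\begin{thm}[\cite{CGHHL1,CGHHL2}]\label{thm:cghhl}
Let $\lambda$ be a contact form on a closed connected three-manifold $Y$.
\begin{itemize}
\item[(i)] If $c_1(\ker\lambda)$ is torsion, then there are two or infinitely many simple periodic orbits.
\item[(ii)] Suppose there are exactly two, $\gamma_1$ and $\gamma_2$, with periods $T_1$ and $T_2$. Then $Y$ is $S^3$ or a lens space, and $\gamma_1,\gamma_2$ are irrationally elliptic and are the cores of a genus one Heegaard splitting. If $Y=S^3$, each of them bounds a disk-like global surface of section, and
\begin{equation}\label{eq:ech}
\vol(S^3,\lambda):=\int_{S^3}\lambda\wedge d\lambda=T_1T_2=\frac{T_1^2}{\vartheta(\gamma_1)}=\frac{T_2^2}{\vartheta(\gamma_2)}.
\end{equation}
\end{itemize}
\end{thm}

The flow itself need not be that of an ellipsoid. Katok \cite{Kat} constructed ergodic examples, and Albers, Geiges and Zehmisch \cite{AGZ} obtained others from pseudo-rotations of the disk. These examples come from the Anosov--Katok method, so they are limits of conjugates of linear flows by construction. This leaves the following rigidity problem.

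\smallskip
\emph{Is every Reeb flow with two periodic orbits a limit of linear ones? Is a star-shaped domain with two closed characteristics symplectically an ellipsoid?}
\smallskip

The first question is a Reeb version of Herman's question on the approximation of pseudo-rotations \cite{Her}. For disk maps, Bramham \cite{Bra} found $C^0$-approximations by periodic maps. B\'eguin, Crovisier, Le Roux and Patou \cite{BCLP} showed that the rigid rotation is a $C^0$-limit of conjugates of any irrational pseudo-rotation of the annulus with the same rotation number. Neither construction is area-preserving. For domains, the known results compare numerical invariants, such as those in \eqref{eq:ech} or the cylindrical capacity, which Edtmair \cite{Edt} computed for dynamically convex domains. To our knowledge, the symplectomorphism type had not been determined. We answer the second question affirmatively for the interior of the domain, and the first one for uniform convergence of the conformal factor.

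A related idea appears in work of Hu, Liu, Ou, Qiao and Salom\~ao \cite{HLOQS}. In the spatial isosceles three-body problem, they regard the two sides of \eqref{eq:ech} as the endpoints $1/\vartheta(\gamma)$ and $\vol/T^2$ of a \emph{twist interval}, where $\gamma$ is a binding orbit of period $T$. They prove that this interval is non-trivial and deduce that there are infinitely many periodic orbits. They also interpret its size as a deviation from the two-orbit case. We prove an estimate of this kind for a larger interval.

Let $R$ be the Reeb vector field of a contact form $\lambda$ on $S^3$. We call a simple periodic orbit $\gamma$ an \emph{elliptic binding} if it bounds a disk-like global surface of section, its linearized return map is conjugate to a rotation, and $\vartheta(\gamma)>0$. Let $a$ be its period and put $b:=a/\vartheta(\gamma)$. By Floquet theory, there are positively oriented, Seifert-framed tubular coordinates $(\varphi,z)\in\R/\Z\times\C$ near $\gamma$, with $z=re^{2\pi i\theta}$, in which
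\begin{equation}\label{eq:floquet}
\dot\varphi=\frac1a+O(r),\qquad \dot z=\frac{2\pi i}{b}\,z+O(r^2).
\end{equation}
Let $\eta$ be a closed one-form on $S^3\setminus\gamma$ equal to $d\theta$ near $\gamma$. It represents the linking number with $\gamma$. By \eqref{eq:floquet}, the function $\eta(R)$ extends continuously to $S^3$, with value $1/b$ on $\gamma$. For an invariant probability measure $\nu$, let
$$
\ell(\nu):=\int_{S^3}\eta(R)\,d\nu .
$$
If $\nu$ is ergodic and $\nu(\gamma)=0$, the ergodic theorem and Poincar\'e recurrence show that $\ell(\nu)$ is the frequency with which a typical orbit crosses the disk. Hence $\ell$ is positive and independent of the choices. We define the \emph{full twist interval}
\begin{equation}\label{eq:interval}
J(\gamma):=\{1/\ell(\nu):\ \nu\text{ is an invariant probability measure}\}=[m_-,m_+]\subset(0,+\infty).
\end{equation}
The measure on $\gamma$ contributes $b$, and the normalized contact volume contributes $\vol(S^3,\lambda)/a$. Thus $a^{-1}J(\gamma)$ contains the interval of \cite{HLOQS}.

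Our first result extends \eqref{eq:ech} from the contact volume to all invariant measures.

\begin{thm}\label{thm:main1}
If a contact form on $S^3$ has exactly two simple periodic orbits $\gamma_1,\gamma_2$, with periods $T_1,T_2$, then $J(\gamma_1)=\{T_2\}$.
\end{thm}

For pseudo-rotations of the disk which behave as rotations on the boundary, the corresponding statement is due to Bechara Senior, Le Calvez and Pirnapasov \cite{BLP}. It follows work of Hutchings \cite{Hut16} and Le Calvez \cite{LeC} on the Calabi invariant. We give a different, elementary proof, which applies directly to flows. It passes to annular sections of very small area and bounds the mean action on them by the rotation of the linearized flow.

Our second result shows that $J(\gamma)$ controls the distance to an ellipsoid. It makes no assumption on the number of periodic orbits.

\begin{thm}\label{thm:main2}
Let $\gamma$ be an elliptic binding of a contact form $\lambda$ on $S^3$, and let $a,b,m_\pm$ be as above. There is a smooth family of diffeomorphisms $\psi_s:\partial E(a,b)\to S^3$, $s\in[1,+\infty)$, such that
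$$
\psi_s^*\lambda=e^{u_s}\lambda_{a,b},\qquad \log\frac{m_-}{b}-\frac1s\leq u_s\leq\log\frac{m_+}{b}+\frac1s .
$$
If a finite group $G$ acts freely on $S^3$, preserving $\lambda$ and $\gamma$, then the maps $\psi_s$ can be chosen equivariant for a free diagonal linear action of $G$ on $\partial E(a,b)$.
\end{thm}

Suppose that $(Y,\lambda)$ has exactly two simple periodic orbits. By Theorem \ref{thm:cghhl}, each of them generates $\pi_1(Y)$. Hence the lifted form on $S^3$ also has exactly two, and they are elliptic bindings. Theorems \ref{thm:main1} and \ref{thm:main2} now give the following.

\begin{cor}\label{cor:contact}
Let $\lambda$ be a contact form on a closed connected three-manifold $Y$ with exactly two simple periodic orbits, of periods $T_1,T_2$. Put $G=\pi_1(Y)$, $a=|G|T_1$ and $b=|G|T_2$. There is a smooth family of diffeomorphisms $\psi_s:\partial E(a,b)/G\to Y$, $s\in[1,+\infty)$, with
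$$
\psi_s^*\lambda=e^{u_s}\lambda_{a,b}\quad\text{and}\quad \|u_s\|_{C^0}\leq 1/s .
$$
\end{cor}

In other words, $\lambda$ is at distance zero from a linear form in the contact Banach--Mazur pseudo-metric, see \cite{RZ}. Since the approximations form a path, we can pass to the limit in the interior of a filling. This gives our main result.

\begin{thm}\label{thm:main3}
Let $X\subset\R^4$ be a star-shaped domain with finitely many closed characteristics, and let $T_1,T_2$ be their actions. Then $\inte X$ is symplectomorphic to $\inte E(T_1,T_2)$.
\end{thm}

Since $\inte X\subset X\subset(1+\varepsilon)\inte X$, the strong form of Viterbo's conjecture holds for such domains.

\begin{cor}
If $X$ is as in Theorem \ref{thm:main3}, then every normalized symplectic capacity of $X$, including the Gromov width, equals $\min\{T_1,T_2\}$.
\end{cor}

There is a parallel statement for geodesic flows. By a \emph{Katok metric} we mean a Finsler metric on $S^2$ whose dual norm is $c(|p|+k\,p(Z))$. Here $c>0$, $|k|<1$, $|p|$ is the round norm, and $Z$ generates the $2\pi$-periodic rotation about an axis.

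\begin{cor}\label{cor:finsler}
If a Finsler metric on $S^2$ has finitely many prime closed geodesics, then its open unit codisk bundle is symplectomorphic to that of a Katok metric with the same two prime lengths.
\end{cor}

\begin{rem}
The examples of \cite{Kat,AGZ} show that the symplectomorphism in Theorem \ref{thm:main3} cannot in general extend to a diffeomorphism of the closed domains. Hofer has suggested that a Diophantine ratio $T_1/T_2$ might force $\partial X$ to be strictly contactomorphic to an ellipsoid, see \cite{CGHHL1}. We do not address this question, nor approximation in the $C^\infty$-topology.
\end{rem}

Finally, we consider Hamiltonian diffeomorphisms of the two-sphere of area $1$. Let $d_H$ be Hofer's metric, and let $\mathcal R_\alpha$ be the rotation by the angle $2\pi\alpha$. Ginzburg and G\"urel \cite{GG} proved that the iterates of a pseudo-rotation return arbitrarily close to the identity in the spectral norm. Our method gives a linearization statement in the stronger metric $d_H$.

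\begin{thm}\label{thm:main4}
Let $f$ be a smooth Hamiltonian diffeomorphism of $S^2$ with finitely many periodic points. There are an irrational number $\alpha$ and Hamiltonian diffeomorphisms $k_j$ such that $d_H(f,k_j^{-1}\mathcal R_\alpha k_j)\to0$. In particular,
$$
d_H(f^n,{\rm Id})=d_H(\mathcal R_{n\alpha},{\rm Id})\leq{\rm dist}(n\alpha,\Z),\qquad\forall n\in\Z .
$$
\end{thm}

The standard facts on invariant measures that we use are collected in Appendix \ref{sec:app}. Angles are measured in full turns from now on.

\section{Proof of Theorem \ref{thm:main1}}\label{sec:collapse}

The proof has two steps. First we bound the winding of an embedded arc around a point by the turning of its tangent vector. Then we apply this bound on a sequence of annular sections whose areas tend to zero.

The first step is a relative of Florio's comparison between linking and torsion \cite{Flo}. The description of the action as an average winding number goes back to Fathi and to Gambaudo and Ghys, see \cite{Bec}. The sections we use are the flow version of the renormalization in \cite{BCLP}.

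For a regular $C^1$ arc $c:[0,1]\to\C$, let $\turn(c)$ be the difference between the maximum and the minimum of a continuous argument of $c'$. For $w\in\C$, let $\mu_w:=\frac1{2\pi}{\rm Im}\frac{dz}{z-w}$ be the angle form around $w$.

\begin{lem}\label{lem:turn}
If $c$ is an embedded regular $C^1$ arc in $\C\setminus\{w\}$, then $\left|\int_c\mu_w\right|\leq\turn(c)+1$.
\end{lem}

\begin{proof}
Let $\tilde c$ be a continuous logarithm of $c-w$. It is again an embedded regular arc. The direction of the chord $\tilde c(t')-\tilde c(t)$, for $t<t'$, extends continuously to the triangle $\{0\leq t\leq t'\leq1\}$, where it is the tangent direction on the diagonal. Let $\Theta(t,t')$ be a continuous argument of it.

Let $t_1\leq t_2$ be parameters at which ${\rm Im}\,\tilde c$ attains its two extreme values. The chords corresponding to $(t_1,t)$, for $t\in[t_1,t_2]$, lie in a closed half-plane. Hence $|\Theta(t_1,t_2)-\Theta(t_1,t_1)|\leq1/2$. The same holds for the chords corresponding to $(t,t_2)$, and so $|\Theta(t_2,t_2)-\Theta(t_1,t_1)|\leq1$.

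Since $c'=\tilde c'e^{\tilde c}$, the function $\Theta(t,t)+\frac1{2\pi}{\rm Im}\,\tilde c(t)$ is a continuous argument of $c'$. Therefore
$$
\left|\int_c\mu_w\right|\leq\frac1{2\pi}\left|{\rm Im}\,\tilde c(t_2)-{\rm Im}\,\tilde c(t_1)\right|\leq\turn(c)+1. \qedhere
$$
\end{proof}

Let $V$ be a smooth vector field on $M=T^2\times[0,1]$, tangent to $\partial M$. For a closed one-form $\zeta$ and an invariant probability measure $\nu$, we write $\langle\zeta,\nu\rangle:=\int\zeta(V)\,d\nu$. This number depends only on the cohomology class of $\zeta$.

\begin{prop}\label{prop:action}
Assume that there are a basis $\zeta_1,\zeta_2$ of $H^1(M;\Z)$ and an irrational number $\alpha$ such that
\begin{equation}\label{eq:cycle}
\langle\zeta_1,\nu\rangle=1\quad\text{and}\quad\langle\zeta_2,\nu\rangle=\alpha
\end{equation}
for every invariant probability measure $\nu$. Let $\beta$ be a smooth one-form with $d\beta=i_V\Omega$, where $\Omega$ is a non-negative three-form and $|\Omega|:=\int_M\Omega>0$. Then $\mathcal A(\nu):=\int\beta(V)\,d\nu$ does not depend on $\nu$.
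\end{prop}

\begin{proof}
By Lemma \ref{lem:fibration}, applied to $\zeta_1$, the normal bundle $TM/\R V$ is trivial. Fix a smooth frame of it. By compactness, there is $K>0$ such that the linearized flow turns every normal vector with angular speed at most $K$ in this frame. The constant $K$ does not depend on the choices below.

Choose coprime integers $p,q$ with $\varepsilon:=q\alpha-p>0$. Since $\alpha$ is irrational, $\varepsilon$ can be taken arbitrarily small. The class $\zeta:=q\zeta_2-p\zeta_1$ is primitive and takes the value $\varepsilon$ on every $\nu$. By Lemma \ref{lem:fibration}, we may write $M=A\times\R/\Z$, with $A=\{1\leq|z|\leq2\}\subset\C$, so that the projection to $\R/\Z$ represents $\zeta$ and increases along $V$.

Let $P:A\to A$ be the return map to $A=A\times\{0\}$. We choose the orientations so that $\omega:=d\beta|_A\geq0$. The measure $\Omega$ is invariant because $d\,i_V\Omega=0$. Hence
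\begin{equation}\label{eq:area}
\int_A\omega=\int_M\zeta\wedge i_V\Omega=\int_M\zeta(V)\,\Omega=\varepsilon|\Omega| .
\end{equation}

Let $\Gamma_n(x)$ be the orbit segment from $x\in A$ to its $n$-th return $P^n(x)$. In what follows $\varepsilon$ is fixed and $n\to+\infty$. By \eqref{eq:cycle} and Lemma \ref{lem:average}, the time averages of any closed one-form converge uniformly to a constant. This has two consequences, both uniform in $x$:
\begin{itemize}
\item[(a)] the duration of $\Gamma_n(x)$ is $n/\varepsilon+o(n)$;
\item[(b)] for each closed one-form $\zeta'$ on $M$, there is a constant $C$ with $\int_{\Gamma_n(x)}\zeta'=Cn+o(n)$.
\end{itemize}

Let $\nu_0\neq\nu_1$ be ergodic. Every orbit meets $A$, so we can choose points $x_0,x_1\in A$ which are generic for $\nu_0,\nu_1$. Join them by a smooth embedded arc $c\subset A$, and put $c_n:=P^n\circ c$. The form $d\beta$ vanishes on the strip swept out by $c$ under the flow. Stokes' theorem and (a) give
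\begin{equation}\label{eq:stokes}
\int_{c_n}\beta-\int_c\beta=\int_{\Gamma_n(x_1)}\beta-\int_{\Gamma_n(x_0)}\beta=\frac n\varepsilon\big(\mathcal A(\nu_1)-\mathcal A(\nu_0)\big)+o(n).
\end{equation}
The same argument applies to the pull-back of $\mu_0$ to $A\times\R/\Z$. By (b), it gives
\begin{equation}\label{eq:hole}
\int_{c_n}\mu_0=o(n).
\end{equation}

We claim that
\begin{equation}\label{eq:turn}
\turn(c_n)\leq\frac{2Kn}{\varepsilon}+o(n).
\end{equation}
The constant frame of $\C$ defines a second frame of the normal bundle over $A\times\R/\Z$, and we may assume that the two frames have the same orientation. A continuous argument of $c_n'(t)$ is the sum of an argument of $c'(t)$ and the total turning of $c'(t)$ along $\Gamma_n(c(t))$ in the second frame. In the fixed frame, this total turning is at most $Kn/\varepsilon+o(n)$ in absolute value, by (a).

Let $\kappa_0:M\to\R/\Z$ be the angle of the first vector of the fixed frame, measured in the second frame. An orientation-preserving linear map changes the lifted angle between two vectors by less than $1/2$. Hence the total turnings in the two frames differ by $\int_{\Gamma_n(c(t))}d\kappa_0$, up to an error of at most $1$. By (b), this integral is $Cn+o(n)$ with $C$ independent of $t$. It therefore contributes $o(n)$ to $\turn(c_n)$, and \eqref{eq:turn} follows.

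Now consider the continuous one-form $\beta_0:=\int_A\mu_w\,\omega(w)$ on $\C$. Its integral over a loop is the $\omega$-integral of the winding number of that loop. Hence $\beta-\beta_0$ has zero integral over every contractible loop in $A$. It follows that
$$
\beta|_A=\beta_0+k\mu_0+dB
$$
for some $k\in\R$ and some bounded $C^1$ function $B$ on $A$. The arc $c_n$ is embedded and has zero area. Fubini's theorem, Lemma \ref{lem:turn}, and equations \eqref{eq:area}, \eqref{eq:hole} and \eqref{eq:turn} give
$$
\left|\int_{c_n}\beta\right|\leq\varepsilon|\Omega|\big(\turn(c_n)+1\big)+o(n)\leq2K|\Omega|\,n+o(n).
$$
Comparing with \eqref{eq:stokes}, we obtain $|\mathcal A(\nu_1)-\mathcal A(\nu_0)|\leq2K|\Omega|\,\varepsilon$. Since $\varepsilon$ can be taken arbitrarily small, $\mathcal A$ is constant on ergodic measures. By ergodic decomposition, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
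Let $M$ be obtained from $S^3$ by replacing each of $\gamma_1,\gamma_2$ with its torus of normal directions. By Theorem \ref{thm:cghhl}, $M$ is diffeomorphic to $T^2\times[0,1]$. The vector field $R$ lifts to a smooth vector field tangent to $\partial M$, and $\lambda$ and $\eta$ lift to smooth forms. The lifted flow has no periodic orbit, since $\gamma_1$ and $\gamma_2$ are irrationally elliptic.

The primitive class $\zeta_1=[\eta]$ is positive on all invariant measures. By Lemma \ref{lem:average}, it has a representative $\eta_1$ with $\eta_1(R)>0$. Put $V:=R/\eta_1(R)$ and $\Omega:=\eta_1\wedge d\lambda$. Then $i_V\Omega=d\lambda$, and $\Omega$ is positive in the interior of $M$. Lemma \ref{lem:franks} gives \eqref{eq:cycle}, so Proposition \ref{prop:action} applies with $\beta=\lambda$.

Every $R$-invariant probability measure $\nu$ on $S^3$ lifts to $M$. The probability measure $\tilde\nu:=\eta_1(R)\nu/\ell(\nu)$ is $V$-invariant, and $\mathcal A(\tilde\nu)=1/\ell(\nu)$. Hence $J(\gamma_1)$ is a point. This point is $T_1/\vartheta(\gamma_1)$, which equals $T_2$ by \eqref{eq:ech}.
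\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:gray}

We first identify $S^3$ with $\partial E(a,b)$ so that the two flows are transverse to the same open book. We then deform both contact forms towards a form which is closed away from the binding, as in Giroux's proof that an open book determines its contact structure \cite{Gir}. The main task is to control the conformal factor along the deformation. For this we subtract a coboundary obtained by time averaging, a device used in Hofer geometry by Polterovich \cite{Pol}.

We abbreviate $\lambda_E:=\lambda_{a,b}$ and $R_E:=R_{a,b}$.

\begin{lem}\label{lem:book}
There is an orientation-preserving identification $S^3=\partial E(a,b)$ such that:
\begin{itemize}
\item[(i)] $\gamma=\{z_2=0\}$, and \eqref{eq:floquet} holds with $z=z_2$;
\item[(ii)] the function $F:=b\,d\theta(R)$ extends to a positive continuous function on $S^3$, equal to $1$ on $\gamma$;
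\item[(iii)] $G$ acts by diagonal linear maps.
\end{itemize}
\end{lem}

\begin{proof}
Choose Floquet coordinates along $\gamma/G$, lift them to $S^3$, and change the framing by an integer twist. This gives coordinates \eqref{eq:floquet} in which $G$ acts by translations of $(\varphi,\theta)$. Setting $z_2=z$ identifies a tube around $\gamma$ with a tube around $\{z_2=0\}$.

Since $\ell>0$, Lemma \ref{lem:average} gives $g_0\in C^\infty(S^3)$ with $\eta(R)+dg_0(R)>0$. Let $\sigma:[0,+\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and supported in $[0,1]$. Put $g_1:=(1-\sigma(r/\delta))g_0$. By \eqref{eq:floquet} we have $dr(R)=O(r^2)$. Therefore
$$
(\eta+dg_1)(R)=\sigma\,\eta(R)+(1-\sigma)\big(\eta(R)+dg_0(R)\big)+O(\delta),
$$
which is positive for small $\delta>0$. Averaging $\eta+dg_1$ over $G$, we obtain an invariant closed form which is positive on $R$ and equals $d\theta$ near $\gamma$.

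This form defines a fibration over $\R/\Z$ of the complement of a small tube around $\gamma$. The complement is a solid torus and the class is primitive, so the fibers are disks. The group $G$ acts on the base by translations. This action is faithful, since an element preserving a fiber would have a fixed point by Brouwer's theorem. The action on $\gamma$ is also faithful. Hence the diagonal linear action of $G$ on $\partial E(a,b)$, determined by the translations of $(\varphi,\theta)$, is free.

The quotients by $G$ of the complements of the two tubes are thus disk bundles over a circle, and they are identified near their boundaries. The group of diffeomorphisms of a disk which are the identity near the boundary is connected \cite{Sma}. So the identification extends to a bundle isomorphism, whose lift is the required map.
\end{proof}

We use Gray's theorem in the following form.

\begin{lem}\label{lem:gray}
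Let $\alpha_t$, $t\in[t_0,t_1]$, be a smooth path of contact forms on a closed manifold, with Reeb vector fields $R_t$. Let $H$ be a smooth function and put $h_t:=(\dot\alpha_t+dH)(R_t)$. There is a diffeomorphism $\psi$ such that
$$
\psi^*\alpha_{t_1}=e^u\alpha_{t_0},\qquad\int_{t_0}^{t_1}\min h_t\,dt\leq u\leq\int_{t_0}^{t_1}\max h_t\,dt .
$$
It depends smoothly on parameters and commutes with the symmetries of the data.
\end{lem}

\begin{proof}
The form $h_t\alpha_t-\dot\alpha_t-dH$ vanishes on $R_t$. Hence it equals $i_{Y_t}d\alpha_t$ for a unique $Y_t\in\ker\alpha_t$. The flow $\psi_t$ of $HR_t+Y_t$ satisfies $\frac{d}{dt}\psi_t^*\alpha_t=(h_t\circ\psi_t)\,\psi_t^*\alpha_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Fix $s\geq1$ and put
$$
c_-:=\frac{b}{m_+}e^{-1/(2s)},\qquad c_+:=\frac{b}{m_-}e^{1/(2s)} .
$$
Since $b\in J(\gamma)$, we have $c_-<1<c_+$. By \eqref{eq:interval}, the mean of $F$ for any invariant probability measure lies in $[b/m_+,b/m_-]$. Lemma \ref{lem:average} gives $g\in C^\infty(S^3)$ with
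\begin{equation}\label{eq:g}
c_-<F+dg(R)<c_+ .
\end{equation}
After averaging, $g$ is $G$-invariant.

Fix a smooth non-decreasing function $\chi_1$ with $\chi_1(0)=0$ and $\chi_1=1$ on $[1,+\infty)$. For $\delta\in(0,1)$, put $\chi(y):=\chi_1(y/\delta)$ and
$$
\kappa:=a(1-\chi(y))\,d\varphi+b\chi(y)\,d\theta .
$$
This is a smooth $G$-invariant one-form on $S^3$. By \eqref{eq:model},
$$
d\kappa=\chi'(y)\,d\lambda_E,\qquad\kappa(R_E)=1,\qquad\kappa(R)=F+(1-\chi)\big(a\,d\varphi(R)-F\big).
$$
Let $N:=\{y\leq\delta\}$. As $\delta\to0$, the function $\kappa(R)$ converges uniformly to $F$, and the suprema of $|R-R_E|$ and $|F-1|$ over $N$ tend to $0$. So for small $\delta$ we have $\kappa(R)>0$, and \eqref{eq:g} implies
\begin{equation}\label{eq:pinch}
0<c_-\lambda(W)<(\kappa+dg)(W)<c_+\lambda(W)\quad\text{for }W=R\text{ on }S^3\text{ and for }W=R_E\text{ on }N .
\end{equation}

Let $\Omega_E:=\lambda_E\wedge d\lambda_E$. Then $d\lambda_E=i_{R_E}\Omega_E$ and $d\lambda=\varrho\,i_R\Omega_E$ for a positive function $\varrho$. If $\alpha=x_1\lambda+x_2\lambda_E+x_3\kappa+x_4\,dg$, with constants $x_i\geq0$, then
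\begin{equation}\label{eq:U}
d\alpha=i_U\Omega_E,\qquad U:=x_1\varrho R+(x_2+x_3\chi')R_E .
\end{equation}
Thus $\alpha$ is a contact form whenever $\alpha(U)>0$, and its Reeb vector field is then $U/\alpha(U)$.

Let $\tau>0$ be small. We join $\lambda_E$ to $\lambda$ by four paths, and apply Lemma \ref{lem:gray} to each of them.

\smallskip
\textbf{Path 1:} $\alpha_t=(1-t)\lambda_E+t\kappa$, for $t\in[0,1-\tau]$. Here $U$ is a positive multiple of $R_E$, and $\alpha_t(R_E)=1$ for all $t$. With $H=0$ we get $h_t=0$.

\smallskip
\textbf{Path 2:} $\alpha_t=\tau\big((1-t)\lambda_E+t\lambda\big)+(1-\tau)\kappa$, for $t\in[0,1]$. Since $\kappa$ is positive on $R$ and on $R_E$, there are constants $c_0,C_0>0$ such that, for all small $\tau$,
$$
\alpha_t(W)\geq c_0,\qquad|\dot\alpha_t(W)|\leq C_0\tau,\qquad W\in\{R,R_E\}.
$$
The coefficients of $R$ and $R_E$ in \eqref{eq:U} are non-negative and never both zero. Hence each $\alpha_t$ is a contact form, and with $H=0$ we get $|h_t|\leq C_0\tau/c_0$. We take $\tau$ so small that this is at most $1/(2s)$.

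\smallskip
\textbf{Path 3:} $\alpha_t=\tau\lambda+(1-\tau)(\kappa+t\,dg)$, for $t\in[0,1]$. Now the coefficient of $R$ in \eqref{eq:U} is positive, and that of $R_E$ vanishes outside $N$. By \eqref{eq:pinch}, both $\lambda$ and $\kappa+dg$ are positive on $U$. So is $\kappa$, and hence each $\alpha_t$ is a contact form. With $H=-(1-\tau)g$ we get $h_t=0$.

\smallskip
\textbf{Path 4:} $\alpha_t=t\lambda+(1-t)(\kappa+dg)$, for $t\in[\tau,1]$. As in Path 3, these are contact forms. By \eqref{eq:pinch}, the function $c:=(\kappa+dg)(U)/\lambda(U)$ takes values in $(c_-,c_+)$. With $H=0$ we get
$$
h_t=\frac{1-c}{t+(1-t)c}.
$$
This expression is decreasing in $c$ and has the sign of $1-c$. For constant $c$, its integral over $t\in[0,1]$ is $-\log c$. Since $c_-<1<c_+$, we conclude that
$$
-\log c_+\leq\int_\tau^1\min h_t\,dt\leq\int_\tau^1\max h_t\,dt\leq-\log c_- .
$$

\smallskip
The composition $\psi_s$ of the four diffeomorphisms is equivariant and satisfies $\psi_s^*\lambda=e^{u_s}\lambda_E$, with
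$$
-\log c_+-\frac1{2s}\leq u_s\leq-\log c_-+\frac1{2s}.
$$
These are the stated bounds.

It remains to make the choices smooth in $s$. The invariant functions satisfying \eqref{eq:g} form a non-empty convex set $\mathcal G_s$, and these sets decrease as $s$ increases. Choose $g^{(n)}\in\mathcal G_{n+1}$ for each integer $n\geq1$, and interpolate smoothly between $g^{(n)}$ and $g^{(n+1)}$ by convex combinations for $s\in[n,n+1]$. This gives a smooth family $g_s\in\mathcal G_s$. The smallness conditions on $\delta$, and then on $\tau$, are uniform for $s$ in compact intervals. Hence $\delta$ and $\tau$ can be chosen as smooth positive functions of $s$, and then $\psi_s$ is smooth in $s$.
\end{proof}

\section{Proof of Theorem \ref{thm:main3}}\label{sec:interior}

We prove a statement about arbitrary Liouville fillings. It uses the usual method of assembling a family of embeddings into a single one, compare \cite{PV}.

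Let $W$ be a Liouville domain whose boundary $(Y,\lambda)$ is as in Corollary \ref{cor:contact}, and put $Y_E:=\partial E(a,b)/G$. The completion $\widehat W$ contains the symplectization $((0,+\infty)\times Y,v\lambda)$, whose complement is the skeleton. We extend $v$ by zero to the skeleton, so that $W=\{v\leq1\}$. The maps $\psi_s$ lift to diffeomorphisms
$$
\Psi_s:(0,+\infty)\times Y_E\to(0,+\infty)\times Y,\qquad\Psi_s(v,x):=\big(ve^{-u_s(x)},\psi_s(x)\big),
$$
which satisfy $\Psi_s^*(v\lambda)=v\lambda_{a,b}$. Put $K_s:=v\circ\Psi_s^{-1}$, again extended by zero. By Corollary \ref{cor:contact},
\begin{equation}\label{eq:K}
e^{-1/s}v\leq K_s\leq e^{1/s}v .
\end{equation}

\begin{prop}\label{prop:interior}
The interior of $W$ is symplectomorphic to $\{K_1<1\}\subset\widehat W$.
\end{prop}

\begin{proof}
The isotopy $\Psi_s\Psi_1^{-1}$ of the symplectization preserves $v\lambda$, so it is Hamiltonian. Multiply its Hamiltonian by a function of $K_s$ which vanishes for $K_s\leq1/4$ and equals $1$ for $K_s\geq1/2$. We obtain a Hamiltonian isotopy $\Phi_s$ of $\widehat W$ which agrees with $\Psi_s\Psi_1^{-1}$ on $\{K_1\geq1/2\}$. In particular,
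$$
\Phi_s(\{K_1\leq r\})=\{K_s\leq r\},\qquad\forall r\geq1/2 .
$$

Choose $1/2\leq r_1<r_2<\cdots$ converging to $1$. Then choose $1\leq s_1<s_2<\cdots$ tending to $+\infty$, with $e^{2/s_n}r_n<r_{n+1}$. Put
$$
B_n:=\{K_1\leq r_n\},\qquad C_n:=\Phi_{s_n}(B_n)=\{K_{s_n}\leq r_n\}.
$$
The union of the $B_n$ is $\{K_1<1\}$. By \eqref{eq:K}, the union of the $C_n$ is $\inte W$.

For $s\in[s_n,s_{n+1}]$, \eqref{eq:K} gives $K_{s_{n+1}}\leq e^{2/s_n}K_s$. Hence the Hamiltonian isotopy $\Phi_{s_{n+1}}^{-1}\Phi_s$, which is the identity at $s=s_{n+1}$, keeps $B_n$ in a compact subset of $\inte B_{n+1}$. Cutting off its Hamiltonian, we find a symplectomorphism $k_n$, compactly supported in $\inte B_{n+1}$, with
$$
\Phi_{s_{n+1}}\circ k_n=\Phi_{s_n}\quad\text{on }B_n .
$$

Define $e_n:=\Phi_{s_n}\circ k_{n-1}\circ\cdots\circ k_1$ on $B_n$. The map $k_{n-1}\circ\cdots\circ k_1$ is supported in $\inte B_n$, so it preserves $B_n$. It follows that $e_n(B_n)=C_n$ and that $e_{n+1}=e_n$ on $B_n$. Thus the maps $e_n$ fit together into a symplectomorphism from $\{K_1<1\}$ onto $\inte W$.
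\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
By Theorem \ref{thm:cghhl}, there are exactly two closed characteristics. We take $W=X$ and $\widehat W=\R^4$. The symplectization of $Y_E=\partial E(T_1,T_2)$ is also $\R^4\setminus\{0\}$. Thus $\Psi_1$ is the lift of a coorientation-preserving contactomorphism of the standard contact three-sphere.

By Eliashberg's theorem \cite{Eli}, every such contactomorphism is contact isotopic to the identity. Lift this isotopy to $\R^4\setminus\{0\}$ and cut off its Hamiltonian near the origin. The result is a symplectomorphism of $\R^4$ which agrees with $\Psi_1$ near $\partial E(T_1,T_2)$. It maps $\inte E(T_1,T_2)$ onto $\{K_1<1\}$, and Proposition \ref{prop:interior} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finsler}]
Let $W\subset T^*S^2$ be the unit codisk bundle, so that $Y\cong\R P^3$. By Theorem \ref{thm:cghhl}, there are exactly two prime closed geodesics, with lengths $T_1,T_2$. Here $G=\{\pm1\}$, and $\partial E(2T_1,2T_2)/G$ is strictly contactomorphic to the unit cotangent bundle of a Katok metric with prime lengths $T_1,T_2$, see \cite{HP}. Every coorientation-preserving contactomorphism of the standard $\R P^3$ is contact isotopic to the identity \cite{Min}. We conclude as in the previous proof, cutting off near the zero section.
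\end{proof}

\section{Proof of Theorem \ref{thm:main4}}\label{sec:hofer}

We use the convention $i_{X_H}\omega=dH$. The Hofer length of an isotopy generated by $H_t$ is $\int(\max H_t-\min H_t)\,dt$, and the resulting metric $d_H$ is bi-invariant.

By Franks' theorem, $f$ has exactly two periodic points. They are fixed and irrationally elliptic, see \cite{Fra92,CKRTZ}. Take coordinates $(x,\varphi)\in[0,1]\times\R/\Z$ with $\omega=dx\wedge d\varphi$. After a conjugation, the fixed points are the poles $p_0=\{x=0\}$ and $p_1=\{x=1\}$, and $df(p_1)=d\mathcal R_\alpha(p_1)$ for an irrational $\alpha$. We identify $S^2\setminus\{p_1\}$ with the open disk $D=\{\pi|z|^2<1\}$, so that $\lambda_0:=x\,d\varphi$ is the standard Liouville form. Fix $\varepsilon>0$.

\smallskip
\textbf{Step 1: the action is almost a coboundary.} Choose a one-periodic Hamiltonian $H_t$ generating $f$, whose flow fixes both poles. Let $A$ be the annulus obtained by blowing up the poles. On $M=A\times\R/\Z$, put
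$$
V:=\partial_t+X_{H_t},\qquad\beta:=\lambda_0+H_t\,dt,\qquad\Omega:=dt\wedge\omega .
$$
Then $d\beta=i_V\Omega$, and $V$ has no periodic orbit. By Lemma \ref{lem:franks}, Proposition \ref{prop:action} applies.

Let $S(z)$ be the integral of $\beta$ along the orbit of $(z,0)$ during unit time. It satisfies $dS=f^*\lambda_0-\lambda_0$. On the boundary circle over $p_1$, the map $f$ is a rigid rotation, so $S$ is constant there. After subtracting this constant, $S$ is a continuous function on $S^2$ with $S(p_1)=0$.

By Proposition \ref{prop:action}, $S$ has mean zero for every $f$-invariant probability measure. Hence its Birkhoff averages converge uniformly to zero. The function $g_n:=\frac1n\sum_{j=0}^{n-1}(n-1-j)\,S\circ f^j$ satisfies
$$
S+g_n\circ f-g_n=\frac1n\sum_{j=0}^{n-1}S\circ f^j .
$$
Take $n$ large and approximate $g_n-g_n(p_1)$ uniformly. This gives a smooth function $g$, compactly supported in $D$, with $|S+g\circ f-g|<\varepsilon$.

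\smallskip
\textbf{Step 2: linearization near $p_1$.} The map $\mathcal R_\alpha^{-1}f$ is tangent to the identity at $p_1$. It therefore has a local generating function vanishing to third order there. Cutting off this function in smaller and smaller disks, we obtain Hamiltonian diffeomorphisms $f'$ which equal $\mathcal R_\alpha$ near $p_1$ and equal $f$ outside these disks. They converge to $f$ in the $C^1$-topology and in $d_H$.

Let $S'$ be the primitive of $f'^*\lambda_0-\lambda_0$ which vanishes near $p_1$. We claim that $S'\to S$ uniformly. Near $p_1$ we have $\lambda_0=d\varphi+\lambda_1$, where $\lambda_1=(x-1)\,d\varphi$ is smooth at $p_1$. So, on a fixed small disk around $p_1$, the function $S'$ is the sum of $\varphi\circ f'-\varphi-\alpha$ and the primitive of $f'^*\lambda_1-\lambda_1$ which vanishes at $p_1$. Since $f'\to f$ in $C^1$, both terms converge uniformly to the corresponding terms for $f$. Outside this disk, $S'-S$ is constant. This proves the claim.

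We may therefore fix $f'$ with
\begin{equation}\label{eq:cob}
d_H(f,f')<\varepsilon\quad\text{and}\quad|S'+g\circ f'-g|<2\varepsilon .
\end{equation}

\smallskip
\textbf{Step 3: Alexander's trick.} Extend $f'$ from $D$ to $\C$ by $\mathcal R_\alpha$, and extend $S'$ and $g$ by zero. For $t\in(0,1]$, let $L_t(z):=\sqrt t\,z$ and $f_t:=L_tf'L_t^{-1}$. Each $f_t$ equals $\mathcal R_\alpha$ near $\partial D$, so it defines a Hamiltonian diffeomorphism of $S^2$.

Let $Z$ be the Liouville vector field of $\lambda_0$. The path $f_t$ is generated by the vector field $t^{-1}(Z-(f_t)_*Z)$. Since $f_t^*\lambda_0-\lambda_0=t\,d(S'\circ L_t^{-1})$, this vector field has the Hamiltonian
$$
S'\circ f'^{-1}\circ L_t^{-1}.
$$
Let $k_t$ be the isotopy generated by $-g\circ L_t^{-1}$, with $k_1={\rm Id}$. By the composition formula for Hamiltonians, the path $k_t^{-1}f_tk_t$ is generated by
$$
(S'+g\circ f'-g)\circ f'^{-1}\circ L_t^{-1}\circ k_t .
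$$
By \eqref{eq:cob}, it follows that $d_H(f',k_t^{-1}f_tk_t)\leq4\varepsilon$ for every $t\in(0,1]$.

The map $\mathcal R_\alpha^{-1}f'$ is compactly supported in $D$. By Smale's theorem \cite{Sma} and Moser's argument, it is generated by a compactly supported Hamiltonian $Q$. Then $\mathcal R_\alpha^{-1}f_t$ is generated by $tQ\circ L_t^{-1}$, so $d_H(f_t,\mathcal R_\alpha)\to0$ as $t\to0$. For small $t$, bi-invariance gives
$$
d_H(f,k_t^{-1}\mathcal R_\alpha k_t)<6\varepsilon .
$$
This proves the first assertion.

For the second, bi-invariance implies $d_H(f^n,k^{-1}\mathcal R_{n\alpha}k)\leq|n|\,d_H(f,k^{-1}\mathcal R_\alpha k)$ for every $k$. Hence $d_H(f^n,{\rm Id})=d_H(\mathcal R_{n\alpha},{\rm Id})$. Finally, for every $j\in\Z$, the rotation $\mathcal R_{n\alpha}$ is generated by $(j-n\alpha)x$, whose oscillation is $|n\alpha-j|$. The proof of Theorem \ref{thm:main4} is complete. \qed

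\appendix
\section{Invariant measures and cross sections}\label{sec:app}

The facts below are classical. The first two go back to Schwartzman \cite{Sch}. Throughout, $V$ is a smooth vector field on a compact manifold $M$, tangent to $\partial M$, with flow $\phi^t$.

\begin{lem}\label{lem:average}
Let $F$ be a continuous function whose mean for every invariant probability measure lies in $[c_1,c_2]$, and let $\varepsilon>0$.
\begin{itemize}
\item[(i)] For all large $T$, the function $F_T:=\frac1T\int_0^TF\circ\phi^t\,dt$ takes values in $(c_1-\varepsilon,c_2+\varepsilon)$.
\item[(ii)] There is $g\in C^\infty(M)$ such that $F+dg(V)$ takes values in $(c_1-\varepsilon,c_2+\varepsilon)$.
\end{itemize}
\end{lem}

\begin{proof}
If (i) failed, a weak limit of normalized long orbit segments would be an invariant measure with mean outside $[c_1,c_2]$. For (ii) we may assume, by uniform approximation, that $F$ is smooth. Then $g:=\frac1T\int_0^T(T-t)\,F\circ\phi^t\,dt$ satisfies $F+dg(V)=F_T$.
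\end{proof}

\begin{lem}\label{lem:fibration}
Let $M=T^2\times[0,1]$, and let $\zeta\in H^1(M;\Z)$ be primitive and positive on all invariant probability measures. Then $M$ is diffeomorphic to $A\times\R/\Z$, where $A$ is a closed annulus, in such a way that the projection to $\R/\Z$ represents $\zeta$ and has positive derivative along $V$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:average}, $\zeta$ is represented by a closed form which is positive on $V$. This form defines a map $M\to\R/\Z$ which is a submersion on $M$ and on $\partial M$, hence a fibration. The fiber is connected and orientable, with fundamental group $\ker\zeta\cong\Z$, so it is an annulus. The monodromy preserves the orientation and each boundary circle, so it is isotopic to the identity.
\end{proof}

\begin{lem}\label{lem:franks}
In the setting of Lemma \ref{lem:fibration}, assume that $V$ has no periodic orbit and preserves a three-form which is positive in the interior of $M$. Complete $\zeta$ to a basis $\zeta,\zeta'$ of $H^1(M;\Z)$. Then there is an irrational number $\alpha$ such that $\langle\zeta',\nu\rangle=\alpha\langle\zeta,\nu\rangle$ for every invariant probability measure $\nu$.
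\end{lem}

\begin{proof}
The return map to $A$ is isotopic to the identity and preserves a finite measure of full support. For such a map, Franks \cite{Fra88} proved that every rational number lying weakly between the rotation numbers of two points is realized by a periodic point. If $\nu$ is ergodic, then $\langle\zeta',\nu\rangle/\langle\zeta,\nu\rangle$ is the rotation number of a typical point, up to a fixed sign and a fixed integer. Since there are no periodic points, these ratios all equal the same irrational number. The general case follows by ergodic decomposition.
\end{proof}

\end{document}
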